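\documentclass[12pt]{article}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\pen}{\operatorname{pen}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Banded Moment Tensors for Gaussian Mixtures:\\
Optimal Density Estimation in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A mixture of $k$ Gaussians in $\R^p$ with identity covariance and bounded
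centers can be estimated from $n$ observations at the Hellinger rate
$\sqrt{p/n}$. Doss, Wu, Yang and Zhou attained this rate in polynomial time
for $k=2$, obtained $(p/n)^{1/4}$ for $k\ge3$, and left the gap open. We
close it for every fixed $k$, with no assumption on separation or weights.
After a spectral step, the moment tensors of the mixture are bandable, and
it suffices to fit a band of $O(pk^{d-1})$ entries at each order $d$. The
method also handles arbitrary centers and variances. It learns a mixture of
$k$ spherical Gaussians to total variation error $\varepsilon$ from
$O(\{k^2p+k^9+k\log(1/\varepsilon)\}/\varepsilon^2)$ observations, in
polynomial time for fixed $k$, and the logarithm disappears when the
variances are equal. A low-degree lower bound matches the leading term
$k^2p/\varepsilon^2$ up to a factor $\log^2(k/\varepsilon)$.
\end{abstract}

\section{Introduction}

Gaussian mixtures are the standard model for a heterogeneous population. When
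components overlap, their centers and weights can be recovered only slowly,
but the density remains easy to estimate in principle. For a fixed number $k$
of components with identity covariance and bounded centers, the minimax
Hellinger risk in dimension $p\le n$ is of order $\sqrt{p/n}$ \cite{DWYZ}.

The obstacle is computation. The estimator behind this rate searches a net
whose size is exponential in $p$. The usual remedy projects the data on their
leading principal components and fits the mixture there. But the projection
can displace a center by $(p/n)^{1/4}$, and the resulting guarantee is of
that order. Doss, Wu, Yang and Zhou \cite{DWYZ} removed this loss for $k=2$
and left open whether a polynomial-time estimator attains $\sqrt{p/n}$ for
$k\ge3$. The same gap appears in learning theory. For spherical mixtures,
about $p/\varepsilon^2$ observations suffice for total variation error
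$\varepsilon$ \cite{ABHLMP}, whereas the polynomial-time algorithm of
\cite{SOAJ} uses about $p/\varepsilon^4$.

We resolve the question with an idea from Tang, Zhang, Han and Wu
\cite{TZHW}. They show that if a cumulant tensor of order $d$ decays away
from a tube of $O(pk^{d-1})$ entries, then estimating only the tube removes
the high-order fluctuations that spoil the plug-in estimator. A mixture has
no ordering of coordinates, but the spectral step creates a substitute. Let
$V$ be the principal subspace. Each tensor index pointing outside $V$ carries
a factor of roughly $(p/n)^{1/4}$. Entries with two or more such indices are
therefore negligible. Entries with at most one form a tube, and they involve
the high-dimensional part of the data only linearly. Projection methods keep
just the entries with no outside index, which explains their loss.

\paragraph{Main Contributions.}
First, we construct a banded minimum-distance estimator and bound its error
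by a banding bias plus a stochastic term. For every fixed $k$ it attains the
minimax Hellinger rate in polynomial time (Theorem~\ref{thm:hellinger}). To
our knowledge this was open for all $k\ge3$.

Second, in total variation we remove all restrictions on centers and
variances, and we obtain the leading term $k\sqrt{p/n}$ with a universal
constant (Theorem~\ref{thm:tv}).

Third, we prove a low-degree lower bound (Theorem~\ref{thm:lowdeg}). It
indicates that the factor $k$ is necessary for efficient algorithms, up to a
logarithm, and that the Hellinger result requires bounded centers.

\paragraph{Organization.}
Section~\ref{sec:estimator} describes the bandable structure and the
estimator. Section~\ref{sec:guarantees} states the upper and lower bounds.
Section~\ref{sec:plugin} gives an application to denoising, and
Section~\ref{sec:computation} treats computation. Proofs and technical lemmas
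are in the appendices.

\subsection{Related Literature}

The closest work is \cite{DWYZ}, which characterizes the Hellinger distance
between bounded mixtures through their moment tensors, and \cite{SOAJ}, which
treats unequal variances. Section~\ref{sec:comparison} compares the rates.
Spectral projection for mixtures is due to Vempala and Wang \cite{VW}.
Diakonikolas and Kane \cite{DK} obtain a much better dependence of the
running time on $k$ than we do, with a sample size that is not rate-optimal.
The bound $\widetilde O(kp/\varepsilon^2)$ of \cite{ABHLMP} takes exponential
time.

Several of our tools are borrowed. The localization of a high-order tensor
and the resulting error decomposition come from \cite{TZHW}, which does not
study mixtures. Keeping the core of a low-rank tensor together with its
first-order arms also appears in tensor regression \cite{ZLRY}. The fitting
criterion is a vector-valued form of the minimum-distance method of Yatracos
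\cite{Yat,DL}. Candidate parameters are generated from sample points as in
\cite{SOAJ,ABHLMP}, and unequal variances are handled by spherical principal
components \cite{Loc}. Computational gaps for clustering with many components
were studied in \cite{Les,Banks}, and our lower bound uses the method of
\cite{KWB}.

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for
the Frobenius norm, $\|\cdot\|_*$ for the nuclear norm, and $\|\cdot\|_1$ for
the $L^1$ norm. The orthogonal projection on a subspace $V$ is $\Pi_V$. The
density of $N(a,\sigma^2I_p)$ is $g_{a,\sigma}$, and $\varphi=g_{0,1}$.
Densities are identified with measures. We put $\TV(f,g)=\|f-g\|_1/2$,
$H^2(f,g)=\int(\sqrt f-\sqrt g)^2$ and $\chi^2(f\|g)=\int(f-g)^2/g$. A random
vector $\xi$ is $1$-sub-Gaussian if
$\E e^{\langle z,\xi\rangle}\le e^{\|z\|^2/2}$ for all $z$. Constants $C,c>0$
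are universal unless a dependence is indicated.

\section{Bandable Moment Tensors and the Banded Estimator}
\label{sec:estimator}

\subsection{Mixtures and Their Moment Tensors}

Let $\cS_{k,p}$ be the class of densities
\[
 f=\sum_{j=1}^kw_jg_{\mu_j,\sigma_j},\qquad
 w_j\ge0,\quad\sum_jw_j=1,\quad\mu_j\in\R^p,\quad\sigma_j>0 .
\]
The subclass $\cS^=_{k,p}$ has $\sigma_1=\dots=\sigma_k$, with the common
value unknown. The subclass $\cS_{k,p}(R)$ has $\sigma_j=1$ and
$\|\mu_j\|\le R$, and is the model of \cite{DWYZ}. We observe i.i.d.\ points
$X_i$ from $f$ and write $J_i$ for their unobserved component labels.

Fix a subspace $V$ of dimension $r$, put $D=p-r$, and decompose
\[
 \mu_j=a_j+\sigma_jb_j,\qquad a_j\in V,\quad b_j\in V^\perp .
\]
For unit variances, the Hermite coefficients of $f$ are the moment tensors
$\mathcal M_d=\sum_jw_j\mu_j^{\otimes d}$. Take a basis whose first $r$
vectors span $V$. The entries of $\mathcal M_d$ with exactly $s$ indices
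larger than $r$ have Frobenius norm at most
$C_d\sum_jw_j\|a_j\|^{d-s}\|b_j\|^s$. Thus $s$ plays the role that the
diameter of a multi-index plays in \cite{TZHW}. Banding keeps the
$O(pr^{d-1})$ entries with $s\le1$. The banded tensors of all orders are the
Hermite coefficients of one function,
\begin{equation}\label{eq:band-unit}
 \sum_jw_j\varphi(x-a_j)\{1+\langle b_j,x\rangle\}.
\end{equation}
We work with this function, which needs no bound on the centers.

\subsection{Bandable Structure}

\begin{definition}[Banding bias]
The banding bias of a mixture along $V$ is
\[
 \tau(V)=\sum_{j=1}^kw_j\min\{\|b_j\|^2,\sqrt p\}.
\]
\end{definition}

To extend \eqref{eq:band-unit} to unequal variances, define
\[
 \varrho(x)=\|\Pi_{V^\perp}x\|,\qquad
 U_V(x)=\sqrt D\,\frac{\Pi_{V^\perp}x}{\varrho(x)},\qquad
 \bar U(x)=(1,U_V(x))\in\R\times V^\perp .
\]
For a parameter $\theta=(w_j,a_j,\sigma_j,b_j)_{j\le k}$, let
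$f_\theta=\sum_jw_jg_{a_j+\sigma_jb_j,\sigma_j}$. Its \emph{banded version}
is
\begin{equation}\label{eq:F}
 F_\theta(x)=\sum_jw_jg_{a_j,\sigma_j}(x)
 \Bigl\{1+\frac{\langle b_j,x\rangle}{\sigma_j}\Bigr\}
 =\langle v_\theta(x),\bar U(x)\rangle,
\end{equation}
where
\[
 v_\theta=\sum_jw_jv_{a_j,\sigma_j,b_j},\qquad
 v_{a,\sigma,b}(x)=g_{a,\sigma}(x)
 \Bigl(1,\frac{\varrho(x)}{\sigma\sqrt D}\,b\Bigr).
\]
The function $F_\theta$ is affine in the high-dimensional parameters
$b_1,\dots,b_k$. If $D=0$, we set $\bar U=1$ and omit every term containing
$\varrho$ or $b_j$.

\subsection{The Banded Estimator}

Split the data into five batches of equal size. This affects only constants,
so from now on $n\ge2$ denotes the size of one batch. If $k^2p+k^9>n$, the
bounds below are trivial and we output $\varphi$. We assume otherwise, and
put
\[
 \delta=\sqrt{p/n},\qquad M=\lceil\delta^{-1}+\log^2n\rceil,\qquad m=2k+1 .
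\]
Then $k\le\delta^{-1}\le M$.

\paragraph{Step 1: the subspace.}
If $p\le2k+30$, take $V=\R^p$. Otherwise use one of two rules.
\begin{itemize}
\item[(a)] \emph{Equal variances.} Let $V$ be spanned by the top $k$
eigenvectors of $\sum_iX_iX_i^\top$, summed over batch 2.
\item[(b)] \emph{Arbitrary variances.} For each $k$-tuple of points of batch
1, let $V_0$ be its span. Let $V_1\subset V_0^\perp$ be spanned by the top
$k$ eigenvectors of $\sum_iU_{V_0}(X_i)U_{V_0}(X_i)^\top$, summed over batch
2. Each of the $n^k$ spaces $V=V_0\oplus V_1$ is a candidate.
\end{itemize}
In all cases
\begin{equation}\label{eq:dim}
 r\le32k,\qquad\text{and either }D=0\text{ or }D\ge30 .
\end{equation}

\begin{lemma}[Bandability after the spectral step]\label{lem:band}
Let $0\le x\le\log n$. Suppose that $f\in\cS^=_{k,p}$ and rule (a) is used,
or that $f\in\cS_{k,p}$ and rule (b) is used. With probability at least
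$1-Ce^{-x}$, some candidate satisfies $\tau(V)\le Ck\sqrt{(p+x)/n}$.
\end{lemma}

\paragraph{Step 2: the grid.}
Identify $V$ with $\R^r$ by an orthonormal basis. Let $\cG$ consist of all
pairs $(a,\sigma)$ of the form
\[
 \sigma=\frac{\|X-X'\|}{\sqrt{2p}}\exp\Bigl(\frac{l}{M\sqrt p}\Bigr),
 \qquad a=\Pi_VX+\sigma z .
\]
Here $X\ne X'$ are among the first $\min(n,M^2)$ points of batch 3, the
integer $l$ satisfies $|l|\le M^2$, and $z\in(M^{-2}\Z)^r$ satisfies
$\|z\|_\infty\le3M$. For the class $\cS_{k,p}(R)$ we instead use
\begin{equation}\label{eq:gridR}
 \cG=\{(a,1):a\in(M^{-2}\Z)^r,\ \|a\|\le R\}.
\end{equation}
Let $\Theta$ be the set of parameters with $w_j\in M^{-1}\Z$,
$(a_j,\sigma_j)\in\cG$ and $\|b_j\|\le1$. The $b_j$ are not discretized.

\paragraph{Step 3: the banded fit.}
Let $\cH$ be the finite class of functions $h=u/\|u\|$, with $0/0=0$, where
\begin{equation}\label{eq:u}
 u(x)=\sum_{j=1}^{2k}g_{a_j,\sigma_j}(x)
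 \Bigl\{A_j+\frac{\varrho(x)}{\sigma_j\sqrt D}B_j\Bigr\},
\end{equation}
$(a_j,\sigma_j)\in\cG$, and $A_j,B_j\in(M^{-2}\Z)^m$ have norm at most one.
For a signed measure $\nu$ and a parameter $\theta$, put
\[
 \|\nu\|_\cH=\max_{h\in\cH}\Bigl\|\int\bar Uh^\top\,d\nu\Bigr\|_*,
 \qquad\pen(\theta)=\sum_jw_j\|b_j\|^2 .
\]
Let $P_n$ be the empirical measure of batch 4. Choose $\widehat\theta$ to
minimize
\begin{equation}\label{eq:Q}
 Q(\theta)=\|F_\theta-P_n\|_\cH+\pen(\theta)
\end{equation}
over $\Theta$, up to an additive error $\delta$. Set
$\widehat f_V=f_{\widehat\theta}\in\cS_{k,p}$.

\paragraph{Step 4: selection.}
If there is one candidate, output $\widehat f=\widehat f_V$. Otherwise let
$\mathcal A$ consist of the sets $\{\widehat f_V>\widehat f_{V'}\}$, and let
$P_n'$ be the empirical measure of batch 5. Output the candidate that
minimizes $\max_{A\in\mathcal A}|\int_A\widehat f_V-P_n'(A)|$, again up to an
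additive error $\delta$.

\section{Statistical Guarantees}\label{sec:guarantees}

\subsection{Upper Bounds}

We begin with a fixed subspace.

\begin{theorem}[Bias and stochastic error]\label{thm:oracle}
Let $f\in\cS_{k,p}$, and let $V$ be a fixed subspace satisfying
\eqref{eq:dim}. For $0\le x\le\log n$, with probability at least $1-Ce^{-x}$,
\[
 \TV(\widehat f_V,f)\le C\tau(V)+C\sqrt{\frac{k^2p+k^9+x}{n}} .
\]
The same holds with the grid \eqref{eq:gridR} if $f\in\cS_{k,p}(R)$.
\end{theorem}

The bias is quadratic in the residuals $b_j$, whereas projection on $V$
incurs a bias that is linear in them. Combining Theorem~\ref{thm:oracle} with
Lemma~\ref{lem:band} gives the rate.

\begin{theorem}[Arbitrary spherical mixtures]\label{thm:tv}
Let $0\le x\le\log n$. With probability at least $1-Ce^{-x}$,
\[
 \TV^2(\widehat f,f)\le\frac Cn\times
 \begin{cases}
 k^2(p+x)+k^9,&f\in\cS^=_{k,p},\text{ with rule (a)},\\
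 k^2(p+x)+k^9+k\log n,&f\in\cS_{k,p},\text{ with rule (b)}.
 \end{cases}
\]
The same bounds with $x=0$ hold for $\E\TV^2(\widehat f,f)$.
\end{theorem}

\begin{theorem}[The minimax Hellinger rate in polynomial time]
\label{thm:hellinger}
Fix $k$ and $R$. Use rule (a) and the grid \eqref{eq:gridR}. Then
$\widehat f\in\cS_{k,p}(R+1)$ is computable in time polynomial in $n$ and
$p$, and for every $f\in\cS_{k,p}(R)$,
\[
 \E H^2(f,\widehat f)\le\E\,\mathrm{KL}(f\|\widehat f)
 \le\E\chi^2(f\|\widehat f)\le C_{k,R}\,\frac pn .
\]
\end{theorem}

\subsection{Lower Bounds}

For $R\ge1$ and $p\le n$, the minimax risk in $H^2$ or $\TV^2$ is at least
$cp/n$ already for a single Gaussian; see \cite{DWYZ}. So
Theorem~\ref{thm:hellinger} is rate-optimal. For fixed $k$, so is
Theorem~\ref{thm:tv}, provided $p\gtrsim\log n$ in the case of unequal
variances.

With unlimited computation the dependence on $k$ is $kp/\varepsilon^2$ up to
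logarithms \cite{SOAJ,ABHLMP}, against our $k^2p/\varepsilon^2$. The next
result concerns this extra factor. Given a prior on $f$, let $L$ be the
likelihood ratio of the $n$ observations with respect to
$\varphi^{\otimes n}$. Let $L^{\le\Delta}$ be its orthogonal projection in
$L^2(\varphi^{\otimes n})$ on polynomials of degree at most $\Delta$.

\begin{theorem}[Low-degree lower bound]\label{thm:lowdeg}
Fix $k\ge3$ and $0<\varepsilon\le1/2$. There are priors on $\cS_{k,p}(R)$,
with $R^2\le C\log(k/\varepsilon)$, under which
$\TV(f,\varphi)\ge\varepsilon$ and $H^2(f,\varphi)\ge\varepsilon/3$ surely,
and which have the following property. If
\[
 n\le\frac{c\,k^2p}{\varepsilon^2\log^2(k/\varepsilon)}
 \qquad\text{and}\qquad\Delta=o(p),
\]
then $\|L^{\le\Delta}\|_{L^2(\varphi^{\otimes n})}$ stays bounded as
$p\to\infty$.
\end{theorem}

\begin{remark}[Interpretation]
An estimator with total variation error below $\varepsilon/3$, with
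probability tending to one, yields a consistent test of $f=\varphi$ against
this prior. A bounded low-degree norm is customary evidence that no
polynomial-time test is consistent \cite{KWB}. It is not a proof of hardness
for all algorithms. In this sense $k^2p/\varepsilon^2$ is optimal up to
$\log^2(k/\varepsilon)$. In the same sense, Hellinger error $\eta$ requires
about $p/\eta^4$ observations once $R^2$ is of order $\log(1/\eta)$.
\end{remark}

\subsection{Consequences and Comparisons}\label{sec:comparison}

\paragraph{Comparison for bounded location mixtures.}
For $k\ge3$, the polynomial-time Hellinger rate in \cite{DWYZ} is
$(p/n)^{1/4}$. Theorem~\ref{thm:hellinger} improves it to $(p/n)^{1/2}$ with
no logarithmic factor, and the output is still a mixture of $k$ Gaussians.

\paragraph{Comparison for general spherical mixtures.}
The algorithm of \cite{SOAJ} uses $O(k^9p\log^2p/\varepsilon^4)$
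observations. By Theorem~\ref{thm:tv},
\[
 n=O\Bigl(\frac{k^2p+k^9+k\log(1/\varepsilon)}{\varepsilon^2}\Bigr)
\]
observations suffice. This improves the dependence on each of $\varepsilon$,
$p$ and $k$. For fixed $k$ and $p\ge\log(1/\varepsilon)$, it also removes the
logarithms from the exponential-time bound of \cite{ABHLMP}.

\section{A Plug-in Application: Empirical Bayes Denoising}\label{sec:plugin}

Let $X=\mu_J+Z$ be a new observation from $f\in\cS_{k,p}(R)$, with
$Z\sim N(0,I_p)$. The Bayes estimator of $\mu_J$ is
$T_f(X)=X+\nabla\log f(X)$. Its plug-in version inherits our rate.

\begin{corollary}[Denoising regret]\label{cor:eb}
The estimator of Theorem~\ref{thm:hellinger} satisfies
\[
 \E\|T_{\widehat f}(X)-\mu_J\|^2-\E\|T_f(X)-\mu_J\|^2\le C_{k,R}\,\frac pn .
\]
\end{corollary}

\section{Computation}\label{sec:computation}

We count operations on real numbers. Elementary functions and random draws
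have unit cost, and singular value decompositions have polynomial cost.
Exhaustive search is confined to the $O(k^2)$ parameters $w_j,a_j,\sigma_j$.
The remaining $kD$ parameters are found by convex optimization.

\begin{proposition}[Running time]\label{prop:time}
With rule (a), a randomized algorithm computes $\widehat f$ in
$n^{O(1)}(2n/p)^{O(k^2)}$ operations, with failure probability at most $1/n$.
Rule (b) multiplies the cost by $n^{O(k)}$. The grid \eqref{eq:gridR}
multiplies it by at most $(1+R)^{O(k^2)}$.
\end{proposition}

For equal variances, error $\varepsilon$ therefore costs
$p^{O(1)}(2k/\varepsilon)^{O(k^2)}$ operations. The failure probability $1/n$
is absorbed in all the bounds above.

\section{Discussion}

The gap between $(p/n)^{1/4}$ and $(p/n)^{1/2}$ comes from one layer of the
moment tensors, which projection discards and which is cheap to estimate.

Three limitations remain. The running time is exponential in $k^2$, and we
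make no claim of practical efficiency. The term $k^9$ has not been optimized.
For unequal variances and $p\ll\log n$, our bound exceeds $p/n$ by the
selection term $k\log n/n$.

\appendix

\section{Proofs}

The technical lemmas used here are in Appendix~\ref{sec:technical}. Since
$x\le\log n$, events of probability $C/n$ are absorbed in $Ce^{-x}$.

\subsection{Proof of Theorem~\ref{thm:oracle}}

\paragraph{The seminorm on banded functions.}
Call a function \emph{invariant} if it depends only on
$(\Pi_Vx,\varrho(x))$. All $v_\theta$ and all $h\in\cH$ are invariant.
Averaging over orthogonal transformations of $V^\perp$ turns
$\bar U\bar U^\top$ into the identity. Hence, for
$F=\langle v,\bar U\rangle$ with $v$ invariant and integrable,
\begin{equation}\label{eq:iso}
 \int\bar Uh^\top F=\int vh^\top,\qquad
 \max\{\|F\|_1,\|F\|_\cH\}\le\int\|v\| .
\end{equation}
We claim that for all $\theta,\theta'\in\Theta$,
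\begin{equation}\label{eq:norming}
 \|F_\theta-F_{\theta'}\|_1\le\|F_\theta-F_{\theta'}\|_\cH+16k\delta .
\end{equation}
Put $v=v_\theta-v_{\theta'}$. It takes values in the span of $(1,0)$ and the
vectors $(0,b_j)$, $(0,b_j')$, which has dimension at most $m$. Let $O$ be a
partial isometry from $\R^m$ onto that span. Then $u=O^\top v$ satisfies
$\|u\|=\|v\|$ and has the form \eqref{eq:u}, with coefficient vectors in the
unit ball. Round their coordinates toward zero to multiples of $M^{-2}$, and
call the result $u^\circ$. Since $\int g_{a,\sigma}\varrho\le\sigma\sqrt D$
for $a\in V$,
\[
 \int\|u-u^\circ\|\le4k\sqrt m/M^2\le8k\delta .
\]
The function $h=u^\circ/\|u^\circ\|$ lies in $\cH$ and satisfies
$\langle h,u\rangle\ge\|u\|-2\|u-u^\circ\|$. Therefore
\[
 \int\|v\|-16k\delta\le\int\langle h,u\rangle
 =\operatorname{tr}\Bigl(O^\top\!\int vh^\top\Bigr)
 \le\Bigl\|\int vh^\top\Bigr\|_* ,
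\]
and \eqref{eq:norming} follows from \eqref{eq:iso}.

By duality we also have
\[
 \|\nu\|_\cH=\sup_{\psi\in\Psi}\Bigl|\int\psi\,d\nu\Bigr|,\qquad
 \Psi=\{\langle Oh,\bar U\rangle:h\in\cH,\ \|O\|\le1\}.
\]
Every $\psi\in\Psi$ satisfies $|\psi|\le\sqrt{1+p}$, and
$\int\psi^2g_{a,\sigma}\le1$ whenever $a\in V$.

\paragraph{The banding bias.}
Let $(X,J)$ be an observation with its label. Given $J$, the projections
$\Pi_VX$ and $\Pi_{V^\perp}X$ are independent. Condition on
$(J,\Pi_VX,\varrho(X))$, which determines every $h(X)$.
Lemma~\ref{lem:direction} gives
\begin{equation}\label{eq:split}
 U_V(X)=\lambda e_J+\xi,\qquad
 \E[\lambda^2\mid J=j]\le2\min\{p,\|b_j\|^2\}.
\end{equation}
Here $e_j=b_j/\|b_j\|$, the scalar $\lambda\ge0$ is determined by the
conditioning, and $\xi$ is conditionally centered and $1$-sub-Gaussian. If
$D=0$, take $\lambda=0$ and $\xi=0$.

Let $\|b\|\le1$, $a\in V$ and $b\in V^\perp$. With $z=(x-a)/\sigma$, we have
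$g_{a+\sigma b,\sigma}/g_{a,\sigma}=\exp(\langle b,z\rangle-\|b\|^2/2)$ and
$\langle b,z\rangle=\langle b,x\rangle/\sigma$. Thus
\begin{equation}\label{eq:taylor}
 \int\Bigl(\frac{g_{a+\sigma b,\sigma}}{g_{a,\sigma}}-1
 -\frac{\langle b,x\rangle}\sigma\Bigr)^2g_{a,\sigma}
 =e^{\|b\|^2}-1-\|b\|^2\le\|b\|^4 .
\end{equation}
By Cauchy--Schwarz,
\begin{equation}\label{eq:pen}
 \|f_\theta-F_\theta\|_1\le\pen(\theta),\qquad\theta\in\Theta .
\end{equation}

Let $\theta^*$ be the true parameter with $b_j$ replaced by zero whenever
$\|b_j\|>1$. We claim that
\begin{equation}\label{eq:bias}
 \pen(\theta^*)\le\tau(V),\qquad
 \max\{\|f-F_{\theta^*}\|_1,\|f-F_{\theta^*}\|_\cH\}\le4\tau(V).
\end{equation}
The first inequality is immediate. By \eqref{eq:taylor} and Cauchy--Schwarz,
a component with $\|b_j\|\le1$ contributes at most $w_j\|b_j\|^2$ to either
distance. A component with $\|b_j\|>1$ contributes at most $2w_j$ to the
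$L^1$ distance. For $\psi\in\Psi$, \eqref{eq:split} gives
\[
 \Bigl|\int\psi\,g_{\mu_j,\sigma_j}\Bigr|
 +\Bigl|\int\psi\,g_{a_j,\sigma_j}\Bigr|
 \le2+\E[\lambda\mid J=j]\le4\min\{\sqrt p,\|b_j\|^2\}
\]
for such a component. This proves \eqref{eq:bias}.

\paragraph{The discretization error.}
For $\|b\|\le1$ we have $\int\|v_{a,\sigma,b}\|\le\sqrt2$, and for
$a,a'\in V$,
\begin{equation}\label{eq:modulus}
 \int\|v_{a,\sigma,b}-v_{a',\sigma',b}\|
 \le\sqrt2\,\frac{\|a-a'\|}\sigma+3\sqrt p\,|\log(\sigma'/\sigma)| .
\end{equation}
To see this, write $v_{a,\sigma,b}(x)=\sigma^{-p}\Phi((x-a)/\sigma)$ with
$\Phi=v_{0,1,b}$. For a unit vector $e\in V$,
\[
 \partial_e\Phi(z)=-\langle e,z\rangle\Phi(z),\qquad
 (p+z\cdot\nabla)\Phi(z)=(p-\|z\|^2)\Phi(z)
 +\varphi(z)\bigl(0,\varrho(z)b/\sqrt D\bigr).
\]
By Cauchy--Schwarz their $L^1$ norms are at most $\sqrt2$ and $2\sqrt p+1$.
Integrating along the translation and then along the dilation gives
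\eqref{eq:modulus}.

Next we show that, with probability at least $1-C/n$, every $j$ with
$w_j\ge\delta$ has a grid point $(a,\sigma)$ with
\begin{equation}\label{eq:close}
 \|a-a_j\|\le C\sigma_j/M,\qquad\sqrt p\,|\log(\sigma/\sigma_j)|\le1/M .
\end{equation}
For the grid \eqref{eq:gridR}, round $a_j$ toward zero. For the other grid,
the expected number of available points with label $j$ is at least
$\min(\sqrt n,M)$. So two such points exist, except with probability
$Ce^{-c\min(\sqrt n,M)}$. Let $X,X'$ be the first two, and put
$s=\|X-X'\|/\sqrt{2p}$. Given the labels, $ps^2/\sigma_j^2$ is $\chi^2_p$.
Chernoff's bound gives
\[
 \PP\{\sqrt p\,|\log(s/\sigma_j)|>M\}
 \le2e^{-c\min(M^2,M\sqrt p)}\le2e^{-cM}.
\]
Also $\|\Pi_VX-a_j\|_\infty\le M\sigma_j$, except with probability
$2re^{-M^2/2}$. Outside these events, some $l$ gives the second inequality in
\eqref{eq:close}. Then $\sigma/\sigma_j\in[1/e,e]$, and some $z$ gives
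$\|a-a_j\|\le\sigma\sqrt r/M^2\le C\sigma_j/M$. A union bound over $j$ proves
the claim, since $M\ge\log^2n$.

Define $\theta^\circ\in\Theta$ from $\theta^*$ as follows. Use the grid
points \eqref{eq:close} when $w_j\ge\delta$, and arbitrary grid points
otherwise. Round each weight by at most $1/M$, keeping the sum equal to one.
Keep the $b_j$ of $\theta^*$. By \eqref{eq:modulus},
$\int\|v_{\theta^\circ}-v_{\theta^*}\|\le Ck\delta$. Together with
\eqref{eq:iso} and \eqref{eq:bias}, this yields
\begin{equation}\label{eq:approx}
 \pen(\theta^\circ)+\|f-F_{\theta^\circ}\|_1+\|f-F_{\theta^\circ}\|_\cH
 \le C\{\tau(V)+k\delta\}.
\end{equation}

\paragraph{The stochastic error.}
Condition on batch 3, so that $\cH$ is fixed. Write $P$ for the law of
$(X,J)$, and let $P_n$ include the labels. Put $W_0=1$ and $\bar e_0=(1,0)$.
For $j\ge1$, put $W_j=\lambda\mathbf 1\{J=j\}$ and $\bar e_j=(0,e_j)$. By
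\eqref{eq:split},
\begin{equation}\label{eq:emp}
 (P_n-P)(\bar Uh^\top)=\frac1n\sum_{i=1}^n(0,\xi_i)h(X_i)^\top
 +\sum_{j=0}^k\bar e_j\,(P_n-P)(W_jh)^\top .
\end{equation}

For the first term, condition on all $(J_i,\Pi_VX_i,\varrho(X_i))$. For fixed
$O$ with $\|O\|\le1$, the process
\[
 h\mapsto n^{-1/2}\sum_i\langle Oh(X_i),(0,\xi_i)\rangle
\]
has sub-Gaussian increments for the $L^2(P_n)$ distance, and it vanishes at
$0\in\cH$. By Lemma~\ref{lem:entropy}, the entropy of $\cH$ at scale $\eta$
is at most $Cmk^6\log(C\sqrt m/\eta)$. Its entropy integral is thus at most
$Ck^4$, and its diameter is at most $2$. Dudley's tail bound
\cite[Theorem 8.1.6]{Ver} shows that the supremum is at most $C(k^4+\sqrt t)$
with probability at least $1-2e^{-t}$. The operator-norm unit ball has a
$1/2$-net of size at most $5^{m(D+1)}$, and the nuclear norm is at most twice
the maximum over that net. After a union bound, the expected maximal nuclear
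norm of the first term is at most $C(k^4+\sqrt{kp})/\sqrt n$.

In the second term, an index $j\ge1$ with $\|b_j\|\le1$ has $PW_j^2\le2w_j$.
Apply Lemma~\ref{lem:entropy} to each of the $m$ coordinates of $h$. These
indices and $j=0$ contribute at most
\[
 \frac{Cmk^3}{\sqrt n}\Bigl(1+\sum_j\sqrt{w_j}\Bigr)\le C\sqrt{k^9/n}
\]
in expectation. An index with $\|b_j\|>1$ contributes at most $(P_n+P)W_j$,
whose expectation is at most $3w_j\min\{\sqrt p,\|b_j\|^2\}$. Hence
\[
 \E\|P_n-f\|_\cH\le C\tau(V)+C\sqrt{(kp+k^9)/n}.
\]

We now use Bousquet's inequality \cite{Bou}. If $|\psi|\le B$ and
$P\psi^2\le s^2$ throughout a separable class, then
$Z=\sup_\psi|(P_n-P)\psi|$ satisfies $Z\le2\E Z+Cs\sqrt{x/n}+CBx/n$ with
probability at least $1-e^{-x}$. For $\Psi$ we may take $B=\sqrt{1+p}$ and, by
\eqref{eq:split}, $s^2=2+\E\lambda^2\le2+2\sqrt p\,\tau(V)$. Moreover,
\[
 \{\sqrt p\,\tau(V)x/n\}^{1/2}\le\tau(V)+\sqrt p\,x/n,
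 \qquad\sqrt p\,x/n\le\delta .
\]
So with probability at least $1-e^{-x}$,
\begin{equation}\label{eq:stoch}
 \|P_n-f\|_\cH\le C\tau(V)+C\sqrt{(kp+k^9+x)/n}.
\end{equation}

\paragraph{Conclusion.}
By \eqref{eq:pen}, \eqref{eq:norming} and the choice of $\widehat\theta$,
\begin{align*}
 \|f_{\widehat\theta}-f\|_1
 &\le\pen(\widehat\theta)+\|F_{\widehat\theta}-F_{\theta^\circ}\|_\cH
 +16k\delta+\|F_{\theta^\circ}-f\|_1\\
 &\le Q(\widehat\theta)+Q(\theta^\circ)+16k\delta
 +\|F_{\theta^\circ}-f\|_1\\
 &\le2Q(\theta^\circ)+17k\delta+\|F_{\theta^\circ}-f\|_1 .
\end{align*}
Finally,
$Q(\theta^\circ)\le\|F_{\theta^\circ}-f\|_\cH+\|P_n-f\|_\cH
+\pen(\theta^\circ)$. Apply \eqref{eq:approx} and \eqref{eq:stoch}. \qed

\subsection{Proof of Theorem~\ref{thm:tv}}

Condition on batches 1 and 2, and apply Theorem~\ref{thm:oracle} to the
candidate supplied by Lemma~\ref{lem:band}. This proves the tail bound when
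there is a single candidate.

Otherwise call that candidate $V^*$, and put
$\eta=\max_{A\in\mathcal A}|P_n'(A)-\int_Af|$. The criterion of Step 4 is at
most $\TV(\widehat f_{V^*},f)+\eta$ at $V^*$. The total variation distance
between two candidates is attained on a set of $\mathcal A$, so it is at most
the sum of their criteria. Therefore
\[
 \TV(\widehat f,f)\le3\TV(\widehat f_{V^*},f)+2\eta+\delta .
\]
The class $\mathcal A$ is independent of batch 5 and has at most $n^{2k}$
members. By Hoeffding's inequality, $\eta\le C\sqrt{(k\log n+x)/n}$ with
probability at least $1-2e^{-x}$.

For the bounds in expectation, integrate the tail over $0\le x\le\log n$, and
use $\TV\le1$ on the remaining event of probability $C/n$. \qed

\subsection{Proofs of Theorem~\ref{thm:hellinger} and Corollary~\ref{cor:eb}}

With the grid \eqref{eq:gridR}, the fitted variances equal one and the fitted
centers have norm at most $R+1$. Lemma~\ref{lem:exp} and Theorem~\ref{thm:tv},
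whose proof applies to this grid, give
\[
 \E\chi^2(f\|\widehat f)
 +\E\int\|\nabla\log f-\nabla\log\widehat f\|^2f
 \le C_{k,R}\,\E\TV^2(\widehat f,f)\le C_{k,R}\,\frac pn .
\]
The inequalities $H^2\le\mathrm{KL}\le\chi^2$ hold for all densities, and the
running time is given by Proposition~\ref{prop:time}. Since
$T_f(X)=\E[\mu_J\mid X]$, the regret in Corollary~\ref{cor:eb} equals the
second expectation on the left. \qed

\subsection{Proof of Theorem~\ref{thm:lowdeg}}

Put $K=\lfloor(k-1)/2\rfloor\ge k/4$, $w=2\varepsilon/K$ and
$R^2=8\log(4K/\varepsilon)$. Draw $\mu_1,\dots,\mu_K$ independently and
uniformly from $\{\pm R/\sqrt p\}^p$, and let
\[
 f=(1-2\varepsilon)\varphi+\frac w2\sum_{j=1}^K(g_{\mu_j,1}+g_{-\mu_j,1}).
\]
The set $\{x:\max_j|\langle x,\mu_j\rangle|\ge R^2/2\}$ has probability at
most $2Ke^{-R^2/8}=\varepsilon/2$ under $\varphi$. Under $f$ it has
probability at least $2\varepsilon(1-e^{-R^2/8})\ge7\varepsilon/4$. Hence
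$\TV(f,\varphi)\ge\varepsilon$ and
$H^2(f,\varphi)\ge\varepsilon(\sqrt{7/4}-\sqrt{1/2})^2\ge\varepsilon/3$.

The low-degree norm is nondecreasing in $n$, so it suffices to treat
$n=\lfloor p/(32R^4w^2)\rfloor$. The data matrix is a signal matrix plus
standard Gaussian noise. In any such model,
\[
 \|L^{\le\Delta}\|^2=\sum_{t\le\Delta}\frac{\E Z^t}{t!},
\]
where $Z$ is the inner product of two independent copies of the signal
\cite{KWB}. Let $s_i\in\R^K$ be the signed indicator vector of the component
of observation $i$, with $s_i=0$ for the central component. Then
$|Z|\le nR^2$ and
\[
 Z=\frac{R^2}p\sum_{l=1}^p\eta_l^\top\Gamma\eta_l',\qquad
 \Gamma=\sum_{i=1}^ns_is_i'^\top,
\]
where the $\eta_l,\eta_l'$ are independent and uniform on $\{\pm1\}^K$.

If $\|B\|_F=1$, then $\langle B,s_is_i'^\top\rangle$ is centered, is bounded
by one, and has variance $w^2$. Bernstein's inequality and a $1/2$-net give
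\begin{equation}\label{eq:gamma}
 \PP\{\|\Gamma\|_F\ge t\}\le5^{K^2}\exp\{-t^2/(16nw^2)\},
 \qquad0\le t\le nw^2 .
\end{equation}
Let $\mathcal E$ be the event $\|\Gamma\|_F\le\min\{nw^2,p/(KR^2)\}$. Given
$\Gamma$, the $p$ summands of $Z$ are independent and symmetric, with
variance $R^4\|\Gamma\|_F^2/p^2$. On $\mathcal E$ they are bounded by one.
Since $\cosh y\le1+y^2$ for $|y|\le1$, on $\mathcal E$ we get
\[
 \sum_{t\le\Delta}\frac{\E[Z^t\mid\Gamma]}{t!}\le\E[\cosh Z\mid\Gamma]
 \le\exp\Bigl(\frac{R^4\|\Gamma\|_F^2}p\Bigr)
 \le\exp\Bigl(\frac{\|\Gamma\|_F^2}{32nw^2}\Bigr).
\]
By \eqref{eq:gamma}, the expectation of the right side over $\mathcal E$ is
at most $1+5^{K^2}$. Again by \eqref{eq:gamma},
$\PP(\mathcal E^c)\le5^{K^2}e^{-c_{k,\varepsilon}p}$. On $\mathcal E^c$ we use
$\sum_{t\le\Delta}|Z|^t/t!\le(enR^2/\Delta)^\Delta=e^{o(p)}$. The
contribution of $\mathcal E^c$ therefore tends to zero. \qed

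\subsection{Proof of Lemma~\ref{lem:band}}

If $V=\R^p$, then $\tau(V)=0$, so assume $p>2k+30$. Call $j$ \emph{heavy} if
$w_j\ge n^{-1/2}$. The other components contribute at most $k\delta$ to
$\tau(V)$, whatever $V$ is. Each statement below about the number of points
from heavy components fails with probability at most
$ke^{-c\sqrt n}\le C/n$, by Chernoff's bound.

\emph{Rule (a).} Let $\sigma$ be the common scale. Condition on the labels of
batch 2, and apply Lemma~\ref{lem:pca} with $Z_i=X_i/\sigma$,
$y_i=\mu_{J_i}/\sigma$ and $q_i=1$. Each heavy label occurs at least $nw_j/2$
times. Hence
\[
 \sum_{j\text{ heavy}}w_j\|b_j\|^2
 \le\frac2n\sum_i\|\Pi_{V^\perp}y_i\|^2\le Ck\sqrt{(p+x)/n}.
\]

\emph{Rule (b).} By Markov's inequality, a point with label $j$ lies within
$2\sigma_j\sqrt p$ of $\mu_j$ with probability at least $3/4$. So batch 1
contains such a point for every heavy $j$. Fix a tuple that includes these
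points, and let $V_0$ be its span. Put $D_0=\dim V_0^\perp$ and
$\beta_j=\Pi_{V_0^\perp}\mu_j/\sigma_j$. Then $D_0\ge p/2$ and $D_0>k+30$,
and
\[
 \|\beta_j\|\le2\sqrt p\le3\sqrt{D_0}\qquad\text{for heavy }j .
\]

In batch 2, condition on the labels and on the radii
$\rho_i=\|\Pi_{V_0^\perp}X_i\|/\sigma_{J_i}$. By Lemma~\ref{lem:direction},
the vectors $Z_i=U_{V_0}(X_i)$ satisfy the assumptions of Lemma~\ref{lem:pca}
in $V_0^\perp$. The conditional mean $y_i$ is a positive multiple of
$\beta_{J_i}$. If $J_i=j$ is heavy and $\rho_i\ge\sqrt{D_0}/2$, then
Lemma~\ref{lem:direction}(iii) gives $\|y_i\|\ge\|\beta_j\|/6$. For
$V=V_0\oplus V_1$ this implies $\|\Pi_{V^\perp}y_i\|\ge\|b_j\|/6$.

Given its label, $\rho_i^2$ dominates a $\chi^2_{D_0-1}$ variable. By
Chebyshev's inequality it exceeds $D_0/4$ with probability at least $1/2$. So
each heavy $j$ has at least $nw_j/4$ indices $i$ of the kind just described.
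Therefore
\[
 \sum_{j\text{ heavy}}w_j\|b_j\|^2
 \le\frac{144}n\sum_i\|\Pi_{V^\perp}y_i\|^2\le Ck\sqrt{(p+x)/n},
\]
which completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:time}}

For one subspace, $|\cG|=M^{O(k)}$. So $|\cH|$ and the number of choices of
$(w_j,a_j,\sigma_j)_{j\le k}$ are both $M^{O(k^2)}$. For the grid
\eqref{eq:gridR}, replace $M$ by $(1+R)M$ in these counts. By \eqref{eq:iso},
\[
 \int\bar Uh^\top F_\theta=\sum_jw_j\Bigl\{(1,0)\int g_{a_j,\sigma_j}h^\top
 +(0,b_j)\int g_{a_j,\sigma_j}\frac{\varrho}{\sigma_j\sqrt D}\,h^\top\Bigr\}.
\]
The integrals on the right do not involve the $b_j$. They are Gaussian
expectations of vectors with uniformly sub-Gaussian coordinates. With
$n^{O(1)}$ Monte Carlo draws each, all of them are found to Euclidean
accuracy $\delta/8$, except with probability $n^{-k-2}$. This determines $Q$
uniformly to within $\delta/4$.

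For each choice of $(w_j,a_j,\sigma_j)_{j\le k}$, the approximate criterion
is convex and $O(1)$-Lipschitz in $(b_1,\dots,b_k)$ on a product of unit
balls. A subgradient is obtained from $|\cH|$ singular value decompositions.
Projected subgradient descent reaches accuracy $\delta/4$ in $O(k/\delta^2)$
steps.

The cost for one subspace is thus $n^{O(1)}M^{O(k^2)}$. Since
$(\log n)^t\le t!\,n$ and $k^2\le n/p$, this is $n^{O(1)}(2n/p)^{O(k^2)}$.
Rule (b) repeats the work $n^k$ times. Step 4 then requires at most $n^{3k}$
probabilities, which are found to accuracy $\delta/2$ by Monte Carlo in the
same way. \qed

\section{Technical Lemmas}\label{sec:technical}

The bound $\Cov\preceq I$ in the first lemma is known from the theory of spin
systems \cite{DLS}. We also need the lower bound in (ii).

\begin{lemma}[Direction of a Gaussian vector]\label{lem:direction}
Let $D\ge30$ and $Y\sim N(b,I_D)$. Put $\rho=\|Y\|$, $U=\sqrt D\,Y/\rho$,
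$\zeta=\rho b/\sqrt D$, $y=\E[U\mid\rho]$ and $\xi=U-y$. Conditionally on
$\rho$:
\begin{itemize}
\item[(i)] $\xi$ is $1$-sub-Gaussian;
\item[(ii)] $y=q\zeta$ for some $q\in(0,1]$, and
$qI-yy^\top/4\preceq\Cov(\xi)\preceq qI$;
\item[(iii)] $\frac12\min\{\|\zeta\|,\sqrt D\}\le\|y\|
\le\min\{\|\zeta\|,\sqrt D\}$.
\end{itemize}
Moreover, $\E\|y\|^2\le2\min\{D,\|b\|^2\}$.
\end{lemma}

\begin{proof}
Let $S$ be uniform on the sphere of radius $\sqrt D$, and let
$\Lambda(z)=\log\E e^{\langle z,S\rangle}$. Given $\rho$, the law of $U$ is
the law of $S$ tilted by $e^{\langle\zeta,S\rangle}$. So
$y=\nabla\Lambda(\zeta)$ and $\Cov(\xi)=\nabla^2\Lambda(\zeta)$.

Put $\nu=D/2-1$ and $\kappa=\sqrt D\|z\|$. Let $j_1<j_2<\cdots$ be the
positive zeros of the Bessel function of order $\nu$. The product formula
\cite[\S15.41]{Wat} gives
\[
 \E e^{\langle z,S\rangle}=\Gamma(\nu+1)(2/\kappa)^\nu I_\nu(\kappa)
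 =\prod_{l\ge1}(1+\kappa^2/j_l^2).
\]
Thus $\Lambda(z)=\sum_l\log(1+\|z\|^2/\gamma_l)$ with $\gamma_l=j_l^2/D$. A
coordinate of $S$ has variance $1$ and fourth cumulant $-6/(D+2)$. Comparing
Taylor coefficients gives
\[
 \sum_l\gamma_l^{-1}=\frac12,\qquad\sum_l\gamma_l^{-2}=\frac1{2(D+2)} .
\]
In particular $\gamma_1\ge8$. With $t_l=2/(\gamma_l+\|z\|^2)$ and
$q=\sum_lt_l\le1$,
\[
 \nabla\Lambda(z)=qz,\qquad
 \nabla^2\Lambda(z)=qI-\Bigl(\sum_lt_l^2\Bigr)zz^\top .
\]
Hence $\nabla^2\Lambda\preceq I$ everywhere, and Taylor's formula at $\zeta$
gives (i). Since $t_l/t_1\ge\gamma_1/\gamma_l$, we have
$q/t_1\ge\gamma_1/2\ge4$. So $\sum_lt_l^2\le t_1q\le q^2/4$, which gives
(ii).

The upper bound in (iii) follows from $q\le1$ and $\|U\|=\sqrt D$. Taking
traces gives $D\le\|y\|^2+Dq$. So either $q\ge1/2$ or $\|y\|^2\ge D/2$, and
the lower bound follows. Finally,
$\E\|\zeta\|^2=\|b\|^2(1+\|b\|^2/D)\le2\|b\|^2$ when $\|b\|^2\le D$, while
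$\|y\|^2\le D$ always.
\end{proof}

\begin{lemma}[Spectral step with unbounded means]\label{lem:pca}
Let $k<D\le n$ and $0\le x\le n$. Let $Z_i=y_i+\xi_i\in\R^D$ for $i\le n$,
where the $y_i$ are deterministic and span a space of dimension at most $k$.
Suppose that the $\xi_i$ are independent, centered and $1$-sub-Gaussian, and
that
\[
 q_iI-y_iy_i^\top/4\preceq\Cov(\xi_i)\preceq q_iI .
\]
Let $W$ be spanned by the top $k$ eigenvectors of
$\widehat S=n^{-1}\sum_iZ_iZ_i^\top$. With probability at least $1-Ce^{-x}$,
\[
 \frac1n\sum_i\|\Pi_{W^\perp}y_i\|^2\le Ck\sqrt{(D+x)/n}.
\]
\end{lemma}

\begin{proof}
Let $Y$ and $\Xi$ have rows $y_i^\top$ and $\xi_i^\top$. Let $\Pi$ be the
projection on the column space of $Y$. Put $\bar q=n^{-1}\sum_iq_i$ and
\[
 \eta_1=\Bigl\|\frac1n\sum_i\{\xi_i\xi_i^\top-\Cov(\xi_i)\}\Bigr\|,
 \qquad\eta_2=\frac{\|\Pi\Xi\|^2}n .
\]
For fixed unit vectors $z$ and $a$, the variables $\langle z,\xi_i\rangle^2$
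are uniformly subexponential, and $a^\top\Xi z$ is $1$-sub-Gaussian. Take
$1/4$-nets of the unit spheres of $\R^D$ and of the range of $\Pi$.
Bernstein's inequality, the sub-Gaussian tail bound and a union bound give
\[
 \eta_1\le C\sqrt{(D+x)/n},\qquad\eta_2\le C(D+x)/n
\]
with probability at least $1-Ce^{-x}$.

A unit vector $z$ with $Yz=0$ has $z^\top\widehat Sz\le\bar q+\eta_1$. By the
Courant--Fischer theorem, the $(k+1)$st largest eigenvalue of $\widehat S$ is
at most $\bar q+\eta_1$. On the other hand, every unit vector $z$ satisfies
\begin{align*}
 z^\top\widehat Sz
 &=\frac{\|Yz\|^2+2\langle Yz,\Pi\Xi z\rangle+\|\Xi z\|^2}n\\
 &\ge\frac{\|Yz\|^2}n-\Bigl(\frac{\|Yz\|^2}{4n}+4\eta_2\Bigr)
 +\Bigl(\bar q-\frac{\|Yz\|^2}{4n}-\eta_1\Bigr).
\end{align*}
For $z\perp W$, the two bounds give $\|Yz\|^2/n\le4\eta_1+8\eta_2$. The
matrix $Y\Pi_{W^\perp}$ has rank at most $k$, so
$\|Y\Pi_{W^\perp}\|_F^2/n\le k(4\eta_1+8\eta_2)$.
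\end{proof}

\begin{lemma}[Complexity of the tests]\label{lem:entropy}
Let $\cH_l$ be the class of $l$th coordinates of the functions in $\cH$. For
every probability measure $P$ and $0<\eta\le1$, its $\eta$-covering number in
$L^2(P)$ is at most $(C/\eta)^{Ck^6}$. For every square-integrable weight
$W$,
\[
 \E\max_{h\in\cH_l}|(P_n-P)(Wh)|\le Ck^3\sqrt{PW^2/n}.
\]
\end{lemma}

\begin{proof}
We use the Karpinski--Macintyre bound \cite{KM} in the form of
\cite[Theorem 8.14]{AB}. Suppose that a class of sets is indexed by $N$ real
parameters. Suppose that membership is decided by $t$ arithmetic operations,
comparisons and exponentials, of which at most $s$ are exponentials. Then the
VC dimension is at most
\[
 \{N(s+1)\}^2+11N(s+1)\{t+\log_2(9N(s+1))\}.
\]
Regard $h$ as a function of $(\Pi_Vx,\varrho(x))\in\R^{r+1}$. Absorb the
normalizing constants of \eqref{eq:u} into $A_j$ and $B_j$, and let all
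parameters be real. Whether a coordinate of $u/\|u\|$ exceeds a threshold is
decided by comparing signs and squares. This gives $N,t\le Ck^2$ and $s=2k$.
So the subgraphs of $\cH_l$ have VC dimension at most $Ck^6$, whatever the
value of $p$. The two claims are the covering bound and the maximal
inequality for VC-subgraph classes \cite[Theorems 2.6.7 and 2.14.1]{vdVW},
the latter applied with envelope $|W|$.
\end{proof}

The equivalence of $H^2$ and $\chi^2$ on $\cS_{k,p}(R)$ is proved in
\cite{DWYZ}. We need a comparison with total variation, which follows from an
inequality of Tur\'an type for exponential sums.

\begin{lemma}[Comparison of distances]\label{lem:exp}
For $f_1,f_2\in\cS_{k,p}(R)$,
\[
 \chi^2(f_1\|f_2)+\int\|\nabla\log f_1-\nabla\log f_2\|^2f_1
 \le C_{k,R}\|f_1-f_2\|_1^2 .
\]
\end{lemma}

\begin{proof}
Constants in this proof depend only on $k$ and $R$. Both densities are
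products of a mixture on the span of all the centers and a standard Gaussian
on its complement. So we may assume $p\le2k$.

Let $y(t)=\sum_{j\le2k}c_je^{\omega_jt}$ with $|\omega_j|\le R$. It solves
the equation $\prod_j(d/dt-\omega_j)y=0$, whose coefficients are bounded.
Hence $\mathbf y=(y,y',\dots,y^{(2k-1)})$ satisfies
$\|\mathbf y(t)\|\le e^{Ct}\|\mathbf y(0)\|$ for $t\ge0$. Over all solutions
of such equations, $\int_0^{1/2}|y|$ is a continuous function of
$(\omega,\mathbf y(0))$. It is positive on the compact set where
$\omega\in[-R,R]^{2k}$ and $\|\mathbf y(0)\|=1$. By homogeneity,
\begin{equation}\label{eq:turan}
 |y(t)|+|y'(t)|\le Ce^{Ct}\int_0^{1/2}|y|,\qquad t\ge0 .
\end{equation}

Put $G_i=f_i/\varphi$ and $G=G_1-G_2$. Then $G$ is a linear combination of
$2k$ functions $e^{\langle\mu,x\rangle}$ with $\|\mu\|\le R$. Fix $x$, and
put $\ell=1+\|x\|$. For $\|z\|\le1$, apply \eqref{eq:turan} to
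$y(t)=G(z+t(x-z)/\ell)$ at $t=\ell$, and average over $z$ in the unit ball.
For $t\le1/2$, the map $z\mapsto z+t(x-z)/\ell$ has Jacobian at least
$2^{-p}$ and takes values in the ball of radius $2$. Therefore
\[
 |G(x)|\le Ce^{C\|x\|}\int_{\|z\|\le2}|G(z)|\,dz
 \le Ce^{C\|x\|}\|f_1-f_2\|_1 .
\]
Applying \eqref{eq:turan} at $t=0$ to $y(t)=G(x+te)$, for unit vectors $e$,
gives the same bound for $\|\nabla G(x)\|$.

Finally, $e^{-R\|x\|-R^2/2}\le G_i(x)\le e^{R\|x\|}$ and
$\|\nabla G_2\|\le RG_2$. The lemma follows by inserting these bounds into
\[
 \chi^2(f_1\|f_2)=\int\frac{G^2}{G_2}\,\varphi,\qquad
 \nabla\log f_1-\nabla\log f_2
 =\frac{\nabla G}{G_1}-\frac G{G_1}\,\frac{\nabla G_2}{G_2},
\]
and using $\int e^{C\|x\|}\varphi\le C$.
\end{proof}

\end{document}
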